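\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\parskip \medskipamount
\numberwithin{equation}{section}
\newcommand{\bca}{{\rm BCap}}
\newcommand{\bsc}{{\rm BScap}}
\newcommand{\cp}{{\rm cap}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Sharp non-intersection probabilities for critical branching random walks below dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that two independent infinite critical branching random walks on $\ZZ^d$, with $d\in\{5,6,7\}$, avoid each other until their spines reach distance $R$. We show that it equals $CR^{-\xi}(1+\mathcal O(R^{-\alpha}))$, with an exponent $\xi$ that does not depend on the offspring distributions, and we construct the pair of trees conditioned never to meet. For a one-sided tree and a two-sided tree, $\xi=8-d$. We also find the scaling limit of the branching capacity of a branching random walk in these dimensions. The proof combines a quantitative invariance principle for intersection events with a regeneration structure across scales.
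\newline
MSC 2020 \emph{subject classifications.} 60J80; 60G50; 60J68.
\end{abstract}

\tableofcontents

\section{Introduction}
Let us first describe the model. Throughout, $d\in\{5,6,7\}$, and $\mu$ is an offspring distribution with mean one, variance $\sigma^2>0$ and a finite third moment. We write $\theta^x$ for the simple random walk started from $x\in\ZZ^d$ and indexed by a $\mu$-Galton--Watson tree, and we use the same letter for its range. A \emph{spinal tree} with parameter $\lambda>0$ is built as follows.
\begin{itemize}
\item Its \emph{spine} is a simple random walk $(X_k)_{k\ge0}$ started from the origin.
\item For $k\ge1$, the $k$-th vertex of the spine has $D_k$ \emph{normal} children. The $D_k$ are i.i.d., with $\EE[D_1]=\lambda\sigma^2/2$ and $\EE[D_1^2]<\infty$.
\item Each normal child is placed at a uniform neighbor of its parent, and starts there an independent copy of $\theta$, which we call a \emph{bush}.
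\end{itemize}
We denote by $T(s,t]$ the set of sites occupied by the spine vertices $s<k\le t$ and by their bushes, and we put $\tau_r=\inf\{k:\|X_k\|\ge r\}$.

There are two main examples. If $\PP(D_1=i)=\sum_{j>i}\mu(j)$, then $\lambda=1$, and $T(0,\infty)$ is the past $\mathcal T^0_-$ of the infinite invariant tree-indexed walk of~\cite{LGL16,BW22,Sch24}. We call this tree \emph{one-sided}. If $\PP(D_1=i)=(i+1)\mu(i+1)$, then $\lambda=2$. Apart from the root and its bushes, we then get the whole invariant tree, or equivalently the critical branching random walk conditioned to survive. We call this tree \emph{two-sided}. The first example enters Zhu's definition~\cite{Zhu16} of the branching capacity of a finite set,
$$\bca(A)=\sum_{x\in A}\PP\big((x+\mathcal T_-^0)\cap A=\emptyset\big).$$

Now let $T$ and $T'$ be independent spinal trees with parameters $\lambda$ and $\lambda'$, possibly with different offspring distributions. We study the events
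$$A(r,R)=\big\{T(\tau_r,\tau_R]\cap T'(\tau'_r,\tau'_R]=\emptyset\big\},\qquad A_R=A(0,R).$$
Non-intersection probabilities of this kind govern the capacity of ranges. They have been computed in the critical dimensions, for one-sided against two-sided objects, following Lawler's work on two walks in $\ZZ^4$~\cite{L91}. Bai and Wan~\cite{BW22} and Schapira~\cite{Sch24} treat a walk and a tree in $\ZZ^6$, and Baran~\cite{Bar24} treats two trees in $\ZZ^8$. In these cases the decay is logarithmic, and the proofs rest on an exact identity and on the concentration of the number of intersections. Below the critical dimension this concentration fails, and we know of no earlier estimate of $\PP(A_R)$ there.

Our main result gives its exact asymptotic behavior. Let $\mathcal F_r$ be the sigma-field generated by the two spines up to $\tau_r$ and $\tau'_r$, together with their bushes.

\begin{thm}\label{main}
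There is an exponent $\xi=\xi_d(\lambda,\lambda')$, depending only on $d$, $\lambda$ and $\lambda'$, and there are constants $C,\alpha\in(0,\infty)$, such that
$$\PP(A_R)=C\,R^{-\xi}\,\big(1+\mathcal O(R^{-\alpha})\big).$$
Moreover, there is a probability measure $\mathbb Q$ on pairs of non-intersecting infinite trees such that
$$\sup_{E\in\mathcal F_{\sqrt R}}\big|\PP(E\mid A_R)-\mathbb Q(E)\big|=\mathcal O(R^{-\alpha}).$$
\end{thm}

For two simple random walks in dimensions two and three, the corresponding theory was built in stages. Burdzy and Lawler~\cite{BL90} identified the lattice exponent with the Brownian one in the plane. Lawler~\cite{L96} obtained estimates up to constants, and Lawler and Vermesi~\cite{LV12} proved exponential mixing for the conditioned Brownian paths in dimension three. Sharp lattice estimates are recent, see~\cite{GLPS}. Theorem~\ref{main} goes through all these stages for trees.

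The exponent is that of two Brownian motions dressed with Brownian snakes. We compute it in the case that corresponds to Baran's theorem.

\begin{thm}\label{exact}
One has $\xi_d(1,2)=8-d$. Furthermore $\xi_d(\lambda,\lambda')>0$ for all $\lambda,\lambda'>0$, and
$$\frac{8-d}{2}\le\xi_d(1,1)\le 8-d\le\xi_d(2,2)\le 2(8-d).$$
\end{thm}

Thus a one-sided tree avoids a two-sided tree with probability asymptotic to $CR^{d-8}$. This is the analogue of Lawler's exact exponent for a one-sided and a two-sided walk~\cite{L91}. We do not determine $\xi_d(1,1)$ or $\xi_d(2,2)$.

Schapira~\cite{Sch24} asked whether the limit theorems for capacities of ranges extend to the branching capacity of a branching random walk. Baran~\cite{Bar24} proved the law of large numbers in dimension eight. Our last result settles the first-order behavior in the lower dimensions. Let $\theta_n$ be $\theta^0$ conditioned to have $n$ vertices, where $n$ runs over the integers for which this makes sense. Let $\mathcal K$ be the range of the Brownian snake driven by a normalized Brownian excursion, that is, the support of ISE. Let $\bsc$ be the Brownian snake capacity of Bai, Delmas and Hu~\cite{BDH1}, recalled in Section~\ref{sec.cont}. Finally let $a_d$ be the constant in the asymptotic $g(x)\sim a_d\|x\|^{2-d}$ of the Green's function of simple random walk.

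\begin{thm}\label{bcap}
One has the convergence in law
$$\frac{\bca(\theta_n)}{n^{(d-4)/4}}\ \longrightarrow\ \frac{4}{\sigma^2d\,a_d}\Big(\frac2{\sigma d}\Big)^{\frac{d-4}2}\,\bsc(\mathcal K),$$
and the limit is almost surely positive.
\end{thm}

The analogous limits are known for the Newtonian capacity of a branching random walk~\cite{BH22}, and for the branching capacity of a simple random walk in $\ZZ^5$~\cite{BDH2}.

Two difficulties are specific to trees. First, we need a polynomial rate of convergence to the continuum. We get it without coupling the bushes, by comparing the semilinear equations satisfied by the hitting probabilities and replacing one tree at a time. Second, a bush can cross many scales at a cost which is only polynomial, with a power that may be smaller than $\xi$. We therefore prove a separation lemma first along record times of the non-intersection probabilities, and then for all scales.

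Several ideas come from other models. Separation lemmas are due to Lawler~\cite{L96}. Regeneration with a mass gap comes from Ornstein--Zernike theory~\cite{CC86}, and our counting argument for regenerations is close to Kesten's pattern theorem~\cite{K63}. Sharp asymptotics are deduced from mixing and a rate of convergence in~\cite{DGLZ}, for percolation arm events. The discrete semilinear equation was used in dimension one by Lalley and Shao~\cite{LS15}.

Section~\ref{sec.prel} contains the comparison of hitting probabilities and a Beurling-type estimate for trees. Theorem~\ref{main} is proved in Section~\ref{sec.main}, and Theorems~\ref{exact} and~\ref{bcap} in Section~\ref{sec.last}.

\section{Preliminaries}\label{sec.prel}
\subsection{Notation and basic estimates}
We write $B(x,r)$ for the closed Euclidean ball, and $F^r$ for the closed $r$-neighborhood of a set $F\subset\mathbb R^d$. The notation $f\lesssim h$ means $f\le Ch$, and $f\asymp h$ means $f\lesssim h\lesssim f$. Constants may depend on the laws of the two trees. A subscript in $\PP_x$ or $\PP_{x,x'}$ gives the starting points of the spines. We put $v_F(x)=\PP(\theta^x\cap F\ne\emptyset)$.

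By~\cite{LS15}, applied to each coordinate, and by Kolmogorov's estimate,
\begin{equation}\label{onearm}
\PP\big(\theta^0\not\subset B(0,r)\big)\lesssim r^{-2},\qquad \PP\big({\rm height}(\theta)\ge k\big)\lesssim k^{-1}.
\end{equation}
Zhu~\cite{Zhu16} proved that $v_A(x)/g(x)\to\bca(A)$ as $\|x\|\to\infty$, that $\bca(B(0,s))\lesssim s^{d-4}$, and that $v_{B(y,s)}(x)\lesssim s^{d-4}\|x-y\|^{2-d}$ when $\|x-y\|\ge2s\ge2$. Summing the last bound along the spine gives, for $s\ge 1$,
\begin{equation}\label{hitball}
\PP_x\big(T(0,\infty)\cap B(y,s)\neq\emptyset\big)\lesssim (s/\|x-y\|)^{d-4}.
\end{equation}

For finite $A\subset\ZZ^d$, let $1/\cp(A)$ be the minimum of the energy $\sum_{a,b}\nu(a)\nu(b)(1+\|a-b\|)^{4-d}$ over probability measures $\nu$ on $A$. Note that $\cp(B(0,s)\cap\ZZ^d)\gtrsim s^{d-4}$. The expected number of pairs of vertices of $\theta^x$ located at $a$ and $b$ is $\mathcal O\big((g(a-x)+g(b-x))(1+\|a-b\|)^{4-d}\big)$. Hence the second moment method, applied to the $\nu$-weighted number of visits to $A$, gives the easy half of the variational characterization of~\cite{ASS23}:
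\begin{equation}\label{second}
v_A(x)\gtrsim \cp(A)\,\|x-y\|^{2-d}\qquad\text{if }A\subset B(y,s)\text{ and }\|x-y\|\ge2s\ge 2.
\end{equation}
In particular $\bca(A)\gtrsim\cp(A)$.

Let $|\theta|$ be the number of vertices of $\theta$. Then $\PP(|\theta|=n)\asymp n^{-3/2}$ for admissible $n$. By~\cite{JM05,Mar20}, with $R_n=(2\sqrt n/(\sigma d))^{1/2}$,
\begin{equation}\label{ise}
R_n^{-1}\theta_n\longrightarrow\mathcal K
\end{equation}
in law for the Hausdorff distance. This holds jointly with the convergence of ${\rm height}(\theta_n)/(dR_n^2)$ to the maximum of the excursion.

\begin{lem}\label{fat}
There is $c>0$ such that for all large $s$, with probability at least $cs^{-2}$,
$$s^2/2\le{\rm height}(\theta^0)\le s^2,\qquad\theta^0\subset B(0,s),\qquad\cp(\theta^0)\ge cs^{d-4}.$$
\end{lem}
\begin{proof}
By~\eqref{ise}, the first two properties and $|\theta|\ge s^4$ hold together with probability $\gtrsim s^{-2}$. Let $\mathcal E$ be the sum of $(1+\|a-b\|)^{4-d}$ over all pairs of vertices of generation at most $s^2$, where $a,b$ are their positions. The expected number of such pairs at tree distance $k$ is $\mathcal O(s^2(k+1))$. As $d<8$,
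$$\EE[\mathcal E]\lesssim s^2\sum_{k\le2s^2}(k+1)^{1+(4-d)/2}\lesssim s^{10-d}.$$
So $\PP(\mathcal E>Ms^{12-d})\lesssim s^{-2}/M$. Take $M$ large, and use that $\cp(\theta^0)\ge|\theta|^2/\mathcal E$ when the height is at most $s^2$.
\end{proof}

\subsection{Continuum trees}\label{sec.cont}
Let $\mathbb N_x$ be the excursion measure of the Brownian snake from $x$, normalized so that the height exceeds $h$ with mass $1/(2h)$. For compact $F$, let $u_F(x)$ be the $\mathbb N_x$-measure of the excursions whose range meets $F$. We use the following facts, see~\cite{LG99,DLG97}.
\begin{itemize}
\item Outside $F$, one has $\Delta u_F=4u_F^2$ and $u_F\lesssim\dist(\cdot,F)^{-2}$. By interior elliptic regularity, the fourth derivatives of $u_F$ are then $\mathcal O(\dist(\cdot,F)^{-6})$.
\item One has $u_{B(y,s)}(x)\asymp s^{d-4}\|x-y\|^{2-d}$ for $\|x-y\|\ge2s$.
\item Lines are polar. This follows by projection, since points are polar in dimension $d-1\ge4$.
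\end{itemize}
The limit $\bsc(F)=\lim_{\|x\|\to\infty}\|x\|^{d-2}u_F(x)$ exists, and is comparable to the Riesz capacity of $F$ for the kernel $\|x\|^{4-d}$~\cite{BDH1,DLG97}.

The \emph{continuum tree} with parameter $\lambda$ consists of a standard Brownian motion $W$ and of a Poisson process of bushes with intensity $2\lambda\,dt\,\mathbb N_{W_t}$. Let $\bT[s,t]$ be the union of $W[s,t]$ and of the bushes attached during $[s,t]$. It is compact, and
\begin{equation}\label{avoid}
\PP(\bT[s,t]\cap F=\emptyset\mid W)=\mathbf 1\{W[s,t]\cap F=\emptyset\}\exp\Big(-2\lambda\int_s^tu_F(W_a)\,da\Big).
\end{equation}
We again write $\tau_r$ for the exit times of the spine. For two independent continuum trees started from the origin, put
$$z(t)=\PP\big(\bT[\tau_1,\tau_t]\cap\bT'[\tau'_1,\tau'_t]=\emptyset\big).$$

Given a \emph{base} $r$, the \emph{piece} of index $k\in\ZZ$ of a lattice or continuum tree is its part between the times $\tau_{2^kr}$ and $\tau_{2^{k+1}r}$. Pieces have two properties in both settings.

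\emph{Decoupling.} By the strong Markov property and Harnack's inequality for exit distributions, there is $\kappa\ge 1$ with the following property (on the lattice, for radii larger than a constant). Take $m$ intervals of indices, any two of which are separated by at least one index. Then the joint law of the corresponding groups of pieces of the two trees is at most $\kappa^{m-1}$ times the product of their laws. Likewise, prescribing the starting points of piece $k$ multiplies the law of the pieces of index larger than $k$ by at most $\kappa$.

\emph{Reach.} By~\eqref{onearm},~\eqref{hitball} and their continuum versions, uniformly in the starting point of the piece,
\begin{equation}\label{reach}
\PP\big(\text{piece }k\not\subset\{x:2^{k-i}r<\|x\|<2^{k+i}r\}\big)\lesssim2^{-i}.
\end{equation}
On the lattice, $\|x\|$ is replaced here by $\|x\|\vee1$.

\subsection{Comparison of hitting probabilities}
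Put $c_0=4/(\sigma^2d)$, and let $P$ be the transition operator of simple random walk.

\begin{lem}\label{pde}
There is $K$ such that for all large $\rho$, all compact $F$, and all $x\in\ZZ^d$ with $\dist(x,F)>(K+1)\rho$,
$$v_F(x)\le c_0\,u_{F^{K\rho}}(x)+\mathcal O(\rho^{-3}),\qquad c_0\,u_F(x)\le v_{F^{K\rho}}(x)+\mathcal O(\rho^{-3}).$$
\end{lem}
\begin{proof}
Let $\Omega$ be the set of such $x$, and let $H$ be $F$ or $F^{K\rho}$. Both $\varphi=c_0u_H$ and $\varphi=v_H$ vanish at infinity and satisfy
\begin{equation}\label{approx}
P\varphi-\varphi=\tfrac{\sigma^2}2\varphi^2+\mathcal O(\rho^{-6})\quad\text{on }\Omega.
\end{equation}
For $c_0u_H$, this is Taylor's formula. For $v_H$, let $f$ be the generating function of $\mu$. Then
$$v_H=1-f(1-Pv_H)=Pv_H-\tfrac{\sigma^2}2(Pv_H)^2+\mathcal O((Pv_H)^3),$$
and $Pv_H\lesssim\rho^{-2}$ by~\eqref{onearm}, which gives~\eqref{approx}.

Let $(\varphi_1,\varphi_2)$ be $(v_F,c_0u_{F^{K\rho}})$ or $(c_0u_F,v_{F^{K\rho}})$. If $x\notin\Omega$ has a neighbor in $\Omega$, then $\varphi_1(x)\lesssim(K\rho)^{-2}$. Moreover $F^{K\rho}$ contains a ball of radius $\rho/4$ whose center is at distance between $\rho$ and $2\rho$ from $x$, so that $\varphi_2(x)\gtrsim\rho^{-2}$. For $K$ large, $\varphi_1\le\varphi_2$ at all such points.

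Hence, if $\varphi_1-\varphi_2$ is positive somewhere in $\Omega$, its maximum over $\Omega$ is attained at a point where $P(\varphi_1-\varphi_2)\le\varphi_1-\varphi_2$. At this point,~\eqref{approx} gives $(\varphi_1-\varphi_2)^2\le\varphi_1^2-\varphi_2^2\lesssim\rho^{-6}$.
\end{proof}

For $R$ large, let $\rho=R^{9/10}$ and $N=R^{21/10}$. By strong approximation~\cite[Chapter 7]{LL10}, we can couple $X$ and $W$ so that the following event has probability $1-\mathcal O(1/R)$:
\begin{equation}\label{coupling}
\tau_{2R}\le N,\qquad\|X_k-W_t\|\le\rho/2\quad\text{whenever }k\le N\text{ and }|t-k/d|\le1.
\end{equation}

\begin{lem}\label{spinal}
Let $K_1=K+4$. Conditionally on the spines, on the event~\eqref{coupling}, one has for all $i<j\le N$ and all compact $F$,
\begin{align*}
\PP\big(T(i,j]\cap F^{K_1\rho}=\emptyset\big)&\le\PP\big(\bT[i/d,j/d]\cap F=\emptyset\big)+\mathcal O(R^{-1/2}),\\
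\PP\big(\bT[i/d,j/d]\cap F^{K_1\rho}=\emptyset\big)&\le\PP\big(T(i,j]\cap F=\emptyset\big)+\mathcal O(R^{-1/2}).
\end{align*}
\end{lem}
\begin{proof}
In each inequality we may assume that the spine on the left avoids $F^{K_1\rho}$. We then replace this set by the smaller set $F^{(K+1)\rho}$, and both spines stay at distance at least $2\rho$ from it. For $H\subset F^{(K+1)\rho}$, the bushes attached at $X_k$ avoid $H$ with probability
$$\EE\big[(1-Pv_H(X_k))^{D_1}\big]=\exp\big(-\tfrac{\lambda\sigma^2}2Pv_H(X_k)+\mathcal O(\rho^{-4})\big).$$
Let $x$ be a neighbor of $X_k$, and let $t\in[(k-1)/d,k/d]$, so that $\|x-W_t\|\le\rho$. Translation invariance and Lemma~\ref{pde} give
\begin{align*}
c_0u_F(W_t)&\le c_0u_{F^\rho}(x)\le v_{F^{(K+1)\rho}}(x)+\mathcal O(\rho^{-3}),\\
v_F(x)&\le c_0u_{F^{K\rho}}(x)+\mathcal O(\rho^{-3})\le c_0u_{F^{(K+1)\rho}}(W_t)+\mathcal O(\rho^{-3}).
\end{align*}
Sum over $k$ and compare with~\eqref{avoid}, noting that $2\lambda/(dc_0)=\lambda\sigma^2/2$. The total error in the exponent is $\mathcal O(N\rho^{-3})=\mathcal O(R^{-3/5})$.
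\end{proof}

\begin{cor}\label{ip}
Let $r\to\infty$, and suppose that the starting point divided by $r$ converges. Then any finite family of pieces with base $r$, rescaled by $r$, converges in law to the continuum pieces with base $1$. The convergence holds for the Hausdorff distance, jointly with the endpoints of the pieces.
\end{cor}
\begin{proof}
Under the coupling, the rescaled spines and exit times converge. Given the spine, the pieces are independent. For each of them, Lemma~\ref{spinal} bounds the upper limit of the probability of hitting a compact set, and the lower limit of the probability of hitting an open set, by the continuum values. This characterizes weak convergence of random closed sets~\cite[Section 1.6]{Mol05}. The diameters are tight by~\eqref{reach}.
\end{proof}

\subsection{A Beurling-type estimate}
We now show that a tree which comes close to another tree is likely to hit it. Order the vertices depth-first, visiting the next spine vertex before the normal children. The \emph{side trees} of a vertex $v$ are the subtrees rooted at those children of strict ancestors of $v$ which come after $v$. A side tree of an ancestor of $v$ is also a side tree of $v$.

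Fix a center $y\in\ZZ^d$, a scale $s$, an integer $J\ge 1$ and a constant $\beta>0$. For $1\le j\le J$, put $s_j=2^js$.
\begin{itemize}
\item The index $j$ is \emph{rich} for $v$ if at least $\beta s_j^2$ side trees of $v$ have their parent in the annulus $\{x:s_j\le\|x-y\|<2s_j\}$.
\item It is \emph{fat} for $v$ if the range of some side tree of $v$ contains a set $A\subset B(y,2s_j)$ with $\cp(A)\ge\beta s_j^{d-4}$.
\end{itemize}
Call $v$ \emph{good} if at least $3J/4$ indices are both rich and fat for $v$. Let ${\rm Bad}_y$ be the event that some vertex located in $B(y,s)$ is not good.

\begin{lem}\label{lines}
There is $\beta>0$ such that the following holds for all large $s$, all $J$, and any root outside $B(y,4s_J)$. For the tree $\theta$, uniformly in $n$,
$$\PP({\rm Bad}_y)\lesssim s^{-2}2^{-100J},\qquad\PP({\rm Bad}_y,\ |\theta|=n)\lesssim s^{-6}2^{-100J}.$$
For the tree $T(0,N]$, one has $\PP({\rm Bad}_y)\lesssim(1+Ns^{-2})2^{-100J}$.
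\end{lem}
\begin{proof}
Consider first a simple random walk which, at each step except possibly one, independently carries a side tree with probability at least $p>0$. For each $j$, follow it from its first entrance into $B(y,3s_j/2)$ until it has moved by $s_j/4$. These time intervals are disjoint, and they precede the entrance into $B(y,2s)$.

Fix $q>0$. If $\beta_1$ is small, the $j$-th interval carries at least $\beta_1s_j^2$ side trees with conditional probability at least $1-q/2$, given the past. Apply Lemma~\ref{fat} to them with radius $\beta_2s_j$. If $\beta_2$ is small, one of them has the properties of that lemma with probability at least $1-\exp(-c\beta_1/\beta_2^2)\ge1-q/2$. So for $\beta$ small, each index fails to be rich and fat with conditional probability at most $q$. Taking $q=2^{-404}$, the probability that the walk enters $B(y,2s)$ with more than $J/4$ failures is at most $2^Jq^{J/4}=2^{-100J}$.

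On ${\rm Bad}_y$, some vertex $w$ is the first of its ancestral line in $B(y,2s)$, is not good, and has a descendant in $B(y,s)$. For $\theta$, use the many-to-one formula. The ancestral line is a walk as above, with $p=\mu(0)$. The descendants of $w$ contribute an independent factor $\mathcal O(s^{-2})$, by~\eqref{onearm}. This proves the first bound.

For $T(0,N]$, the case where $w$ is on the spine contributes $2^{-100J}$. Otherwise, sum over the time $k\le N$ at which the line leaves the spine. Each $k$ contributes $\mathcal O(\EE[D_1]s^{-2}2^{-100J})$.

Finally, the argument did not use the $m$ side trees attached before the line has moved by $s$ from the root. Given everything else, they make the total size equal to $n$ with probability $\mathcal O((1+m)^{-2})$. This is the local limit theorem for variables in the domain of attraction of a stable law of index $1/2$. Since $\EE[(1+m)^{-2}]\lesssim s^{-4}$, the second bound follows.
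\end{proof}

Say that $F\subset\ZZ^d$ is \emph{thick} at $y$ if $\cp(F\cap B(y,2s_j))\ge\beta s_j^{d-4}$ for at least $3J/4$ indices $j$. A tree which meets $B(y,s)$ is thick at $y$, unless ${\rm Bad}_y$ occurs. We take the same $\beta$ for both trees.

\begin{lem}\label{beurling}
Let $F$ be thick at every point of a finite set $Y$, and let $H=\bigcup_{y\in Y}B(y,s)$. Let $\Theta$ be either $\theta$, or a spinal tree stopped at a finite stopping time of its spine. Then, for some $c>0$,
$$\PP\big(\Theta\cap H\ne\emptyset,\ \Theta\cap F=\emptyset,\ \text{no }{\rm Bad}_y\text{ with }y\in Y\text{ occurs}\big)\lesssim e^{-cJ}\,\PP(\Theta\cap H\neq\emptyset).$$
\end{lem}
\begin{proof}
Explore $\Theta$ in depth-first order, revealing the position and the number of children of each visited vertex. Stop at the first vertex $v$ located in $H$, say in $B(y,s)$. We then know which indices are rich for $v$, and the side trees of $v$ are unexplored independent copies of $\theta$.

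We may assume that at least $3J/4$ indices are rich. Then, for at least $J/2-3$ indices $j$, the index $j+3$ is rich and $\cp(F\cap B(y,2s_j))\ge\beta s_j^{d-4}$. Each such $j$ provides its own $\beta s_j^2$ side trees, and each of these hits $F$ with probability $\gtrsim s_j^{-2}$, by~\eqref{second}. They all miss $F$ with probability $\mathcal O(e^{-cJ})$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec.main}
\subsection{A quantitative invariance principle}
For $R=tr$ with $t\ge2$, and $\eta\in(0,1/4)$, put
$$T_+=T(\tau_{r-\eta r},\tau_{R+\eta r}],\qquad T_-=T(\tau_{r+\eta r},\tau_{R-\eta r}],$$
and define $T'_\pm$ in the same way. This notation is used only in the present subsection.

\begin{lem}\label{nearmiss}
There are $C,\delta>0$ such that, whenever $\eta r$ is large enough,
$$\PP\big(\dist(T_+,T'_+)\le\eta r,\ T_-\cap T'_-=\emptyset\big)\le Ct^C\eta^\delta.$$
\end{lem}
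\begin{proof}
We may assume that $\eta$ is small. Let $x_1=X_{\tau_{r-\eta r}}$, $x_2=X_{\tau_{R-\eta r}}$ and $h=\eta^{1/4}r$. Outside an event of probability $\mathcal O(\eta^{1/4})$, the following three properties hold, as well as those obtained by exchanging the trees.

(i) The sets $T(\tau_{r-\eta r},\tau_{r+\eta r}]$ and $T(\tau_{R-\eta r},\tau_{R+\eta r}]$ lie in $B(x_1,h)$ and $B(x_2,h)$ respectively. Indeed, by the gambler's ruin estimate, each of them lasts at most $\eta r^2$ steps, except with probability $\mathcal O(\eta^{1/2})$. We then use Doob's inequality for the spine and~\eqref{onearm} for the bushes.

(ii) The tree $T'(0,\infty)$ avoids $B(x_1,4h)\cup B(x_2,4h)$. This follows from~\eqref{hitball}.

(iii) One has $\tau_{2R}\le R^2/\eta$ and $T_+\subset B(0,R/\eta)$.

Put $s=2\eta r$, and choose $J$ with $4s_J\le h<8s_J$, so that $2^J\asymp\eta^{-3/4}$. Let $Y\subset\ZZ^d$ be an $\eta r$-net of $B(0,R/\eta)$ with $\mathcal O((t/\eta^2)^d)$ points. If (i)--(iii) hold and $\dist(T_+,T'_+)\le\eta r$, then both $T_-$ and $T'_-$ meet $B(y,s)$ for some $y\in Y$ at distance more than $h$ from their two roots.

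By Lemma~\ref{lines}, the probability that (iii) holds and ${\rm Bad}_y$ occurs for $T_-$ or $T'_-$, for some $y\in Y$ at distance more than $h$ from both roots, is
$$\mathcal O\big((t/\eta^2)^d\cdot t^2\eta^{-3}\cdot\eta^{75}\big)=\mathcal O(t^9\eta).$$
Now condition on $T'_-$ and on the two roots. Apply Lemma~\ref{beurling} to $\Theta=T_-$ and $F=T'_-$, with those centers at which $T'_-$ is thick. The remaining probability is $\mathcal O(e^{-cJ})$.
\end{proof}

\begin{prop}\label{rate}
There are $C,\delta>0$ such that for all $r\ge1$ and $t\ge2$,
$$|\PP(A(r,tr))-z(t)|\le Ct^Cr^{-\delta}.$$
\end{prop}
\begin{proof}
Let $R=tr$, $\rho=R^{9/10}$ and $\eta=2K_1\rho/r$, where $K_1$ is valid for both trees. We may assume that $R$ is large and $\eta<1/8$. Put
$$p_-=\PP(\dist(T_+,T'_+)>\eta r),\qquad p_+=\PP(T_-\cap T'_-=\emptyset).$$
Then $p_-\le\PP(A(r,R))\le p_+$, and $p_+-p_-\le Ct^C\eta^\delta$ by Lemma~\ref{nearmiss}.

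Write $\bT=\bT[\tau_r,\tau_R]$, and similarly $\bT'$. On the event~\eqref{coupling}, the time interval of $\bT$, multiplied by $d$, lies between those of $T_-$ and $T_+$. Apply Lemma~\ref{spinal} to the first tree conditionally on the second, and then to the second conditionally on the first. This gives
$$p_-\le\PP\big(\dist(\bT,T'_+)>K_1\rho\big)+\mathcal O(R^{-1/2})\le z(t)+\mathcal O(R^{-1/2}).$$
In the same way, $\PP(\dist(\bT,\bT')>\eta r)\le p_++\mathcal O(R^{-1/2})$.

Finally, $\PP(0<\dist(\bT,\bT')<2\eta r)\lesssim t^C\eta^\delta$. Indeed, the event is open and its probability depends only on $t$ and $\eta$, so the bound passes to the limit from Lemma~\ref{nearmiss}, by Corollary~\ref{ip}. Since $\eta\lesssim tr^{-1/10}$, the result follows.
\end{proof}

\subsection{The continuum exponent}
In this subsection the trees are continuum trees and the base is $1$. Let $\bA[a,b)$ be the event that the pieces of the first tree with indices in $[a,b)$ are all disjoint from those of the second. Put $z_n=z(2^n)=\PP(\bA[0,n))$, and $z_n=1$ for $n\le0$.

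Let $e$ be the first coordinate vector, $\mathcal C=\{x:x\cdot e>\|x\|/2\}$, and $U=\{x:\|x\|=1,\ x\cdot e>3/4\}$. Define the open sets
$$I_j=\{\|x\|<2^{j-1}\}\cup\big(\mathcal C\cap\{\|x\|<2^{j+1}\}\big),\qquad O_j=\{\|x\|>2^{j+1}\}\cup\big(\mathcal C\cap\{\|x\|>2^{j-1}\}\big).$$
The sets $I_j$ increase, the sets $O_j$ decrease, and $I_j\cap(-O_j)=\emptyset$.

We call $j$ a \emph{junction} for a family of pieces if the following holds. The pieces of the first tree lie in $I_j$ when their index is less than $j$, and in $O_j$ otherwise, and the first spine exits $B(0,2^j)$ in a direction of $U$. The second tree does the same with $-I_j$, $-O_j$ and $-U$. Pieces of different trees on different sides of a junction cannot meet. We call $j$ a \emph{regeneration} if $j$ and $j+1$ are both junctions.

Let $G[a,b)$ be the event that $\bA[a,b)$ holds, that the pieces with indices in $[a,b)$ lie in $O_a\cap I_b$ for the first tree and in $-(O_a\cap I_b)$ for the second, and that the exit directions at radius $2^b$ are in $U$ and $-U$. Then $G[a,b)\cap G[b,c)\subset G[a,c)$. Hence
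$$S_n=\inf\big\{\PP_{x,x'}(G[0,n)):x\in\overline U,\ x'\in-\overline U\big\}$$
satisfies $S_{m+n}\ge S_mS_n$. Clearly $S_n\lesssim z_n$. All these definitions also make sense on the lattice, after multiplying the sets by the base.

We use the following remark to steer trees. If a spine stays at a positive distance from the complement of an open set during a time $\tau$, then by~\eqref{avoid} and~\eqref{onearm} in the continuum, its bushes stay in this set with probability at least $e^{-C\tau}$. So a tree follows any given open tube with positive probability. If the tube ends by crossing a sphere, the exit point has, on this event, a density bounded below on compact parts of the crossing. This is the positivity of the Poisson kernel of $\frac12\Delta-C$. In particular $S_1>0$.

By decoupling, the sequence $\kappa z_{n-1}$ is submultiplicative. We define
\begin{equation}\label{defxi}
\xi=-\lim_{n\to\infty}n^{-1}\log_2z_n\in[0,\infty).
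\end{equation}
Fekete's lemma gives $z_n\gtrsim2^{-\xi n}$. From $S_n^j\le S_{jn}\lesssim z_{jn}$, we get $S_n\le2^{-\xi n}$.

Let $x=W_{\tau_1}$ and $y=W_{\tau_{2^n}}$. Let $\Gamma_{\rm in}$ be the $\delta$-neighborhood of the segment $[0,x]$. Let $\Gamma_{\rm out}$ be the union of $\{w:\|w\|\ge2^n/\delta\}$ and of the $\delta2^n$-neighborhood of the half-line $\{ty:t\ge1\}$. Let $H_n(\delta)$ be the event that the pieces of the second tree with indices in $[0,n)$ avoid $\Gamma_{\rm in}\cup\Gamma_{\rm out}$, and that the same holds with the trees exchanged.

\begin{lem}\label{steer}
For each small $\delta$ there are $\ell$ and $c>0$ such that the following holds for all $n\ge1$, $x_0\in2^{-\ell}\overline U$ and $x_0'\in-2^{-\ell}\overline U$. If $E\subset\bA[0,n)\cap H_n(\delta)$ is determined by the pieces with indices in $[0,n)$, then
$$\PP_{x_0,x_0'}\big(E\cap G[-\ell,n+\ell)\big)\ge c\,\PP(E).$$
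\end{lem}
\begin{proof}
Partition the unit sphere into finitely many cells of diameter at most $\delta^3$. By summation, we may assume that $E$ prescribes the cells containing $x$, $x'$, $2^{-n}y$ and $2^{-n}y'$. On $H_n(\delta)$, one has $\|x-x'\|\ge\delta$ and $\|y-y'\|\ge\delta2^n$. Take $\ell$ with $2^{-\ell}<\delta/100$.

We choose two disjoint inner tubes, depending only on the cells. The first one contains $2^{-\ell}\overline U$, leaves $B(0,2^{1-\ell})$ inside $\mathcal C$, turns inside $B(0,\delta/2)$, and then runs radially through the cell of $x$. The second one does the same from $-2^{-\ell}\overline U$ to the cell of $x'$. Similarly, we choose two disjoint outer tubes. They run radially from the cells of $y$ and $y'$, turn outside $B(0,2^{n+1}/\delta)$, and end in $\mathcal C$ and $-\mathcal C$ at $2^{n+\ell}U$ and $-2^{n+\ell}U$.

The tubes of each tree lie in its own sets $\Gamma_{\rm in}$ and $\Gamma_{\rm out}$, which the other tree avoids on $E$. So $G[-\ell,n+\ell)$ holds if $E$ holds and the added pieces follow their tubes. The inner tubes are followed with an exit density bounded below on the prescribed cells. The outer tubes are followed with a probability bounded below. By scaling, the constants do not depend on $n$.
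\end{proof}

\begin{prop}\label{upto}
One has $z_n\asymp S_n\asymp2^{-\xi n}$. Moreover,
$$\sup_n\ 2^{\xi n}\,\PP\big(\bA[0,n)\setminus H_n(\delta)\big)\longrightarrow0\quad\text{as }\delta\to0.$$
\end{prop}
\begin{proof}
Suppose that, for some $C_1$, the integer $n$ satisfies
\begin{equation}\label{record}
z_{n-j}\le C_12^{(\xi+1/4)j}z_n\quad\text{for all }j\ge0.
\end{equation}
Let $\eta_k(\delta)$ be the probability that piece $k$ of the second tree meets $\Gamma_{\rm in}$. By~\eqref{reach}, $\eta_k(\delta)\lesssim2^{-k}$. Since the pieces are compact and lines are polar, $\eta_k(\delta)\to0$ as $\delta\to0$, for each $k$.

Apply decoupling to the groups $\{0\}$, $[2,k-2]$, $\{k\}$ and $[k+2,n-1]$, merging the first three if $k\le3$. The point $x$ is independent of the second tree, so
$$\PP\big(\bA[0,n),\text{ piece $k$ of the second tree meets }\Gamma_{\rm in}\big)\lesssim z_{k-3}\,z_{n-k-2}\,\eta_k(\delta)\lesssim C_12^{k/2}\eta_k(\delta)\,z_n.$$
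Here we used~\eqref{record}, and the bound $z_k\lesssim2^{-(\xi-1/4)k}$ that follows from~\eqref{defxi}. The same argument applies to $\Gamma_{\rm out}$ and piece $n-1-k$, and with the trees exchanged. By dominated convergence,
\begin{equation}\label{sep}
\PP\big(\bA[0,n)\setminus H_n(\delta)\big)\le C_1\,\epsilon(\delta)\,z_n,
\end{equation}
where $\epsilon(\delta)\to0$ does not depend on $n$. Choose $\delta$ with $C_1\epsilon(\delta)\le1/2$. Lemma~\ref{steer} then gives $z_n\lesssim S_{n+2\ell}\le2^{-\xi n}$, with a constant depending only on $C_1$.

The record times of the sequence $2^{(\xi+1/4)n}z_n$ satisfy~\eqref{record} with $C_1=1$. For an arbitrary $n$, let $n_*\le n$ be the last record time. Then
$$z_n\le2^{-(\xi+1/4)(n-n_*)}z_{n_*}\lesssim2^{-\xi n}.$$
Thus $z_n\asymp2^{-\xi n}$, and~\eqref{record} holds for all $n$ with a single $C_1$. Now~\eqref{sep} and Lemma~\ref{steer} give the other two claims.
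\end{proof}

We next take two independent copies of the pair of trees. Let $\mathcal N_{L,w}$ be the event that both copies satisfy $\bA[0,L)$, and that no $j\in[w,L-w)$ is a regeneration in both copies for the pieces with indices in $[0,L)$.

\begin{lem}\label{regen}
For every $\varepsilon_0>0$, there is $\gamma\in(0,1/4)$ such that for all large $w$, some $L\in[w/\gamma,2w/\gamma]$ satisfies $\PP(\mathcal N_{L,w})\le\varepsilon_04^{-\xi L}$.
\end{lem}
\begin{proof}
Let $E_L$ be the part of $\mathcal N_{L,w}$ on which both copies satisfy $H_L(\delta)$. By Proposition~\ref{upto}, we can fix $\delta$ so that $\PP(\mathcal N_{L,w}\setminus E_L)\le\frac12\varepsilon_04^{-\xi L}$ for all $L$ and $w$.

Let $\ell$ and the starting points be as in Lemma~\ref{steer}, and let $n>2w/\gamma+\ell+1$. Let $\Xi_L$ be the event that $E_L$ holds and both copies satisfy
$$G[-\ell,L+\ell)\cap G[L+\ell,L+\ell+1)\cap G[L+\ell+1,n).$$
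Lemma~\ref{steer} is an inequality between measures, so it applies to the two copies at once. Together with Proposition~\ref{upto}, it shows that $\Xi_L$ has probability at least $c\,\PP(E_L)4^{-\xi(n-L)}$, where $c$ depends only on $\delta$.

On $\Xi_L$, consider the first index $j\ge w$ which is a regeneration in both copies for the pieces with indices in $[-\ell,n)$. It lies in $[L-w,L+\ell]$, because a regeneration for a family of pieces is also one for any subfamily. So a configuration belongs to at most $w+\ell+1$ of the events $\Xi_L$. Their union has probability $\mathcal O(4^{-\xi n})$. Therefore
$$\sum_{w/\gamma\le L\le2w/\gamma}4^{\xi L}\,\PP(E_L)\le C(\delta)\,(w+\ell+1).$$
If $\gamma$ is small and $w\ge\ell+1$, one of the terms is at most $\varepsilon_0/2$.
\end{proof}

\subsection{Rough bounds on the lattice}
\begin{lem}\label{rough}
Let $a>0$.

{\rm(i)} Whatever their starting points, $m$ consecutive pieces of the two lattice trees do not intersect with probability at most $C_a2^{-(\xi-a)m}$.

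{\rm(ii)} Take the base equal to $1$. For all $n$ in some infinite arithmetic progression, the following has probability at least $c_a2^{-(\xi+a)n}$: the event $A_{2^n}$ holds, $n$ is a junction for $T(0,\tau_{2^n}]$ and $T'(0,\tau'_{2^n}]$, and these two sets do not contain the origin.

In particular $\PP(A_R)=R^{-\xi+o(1)}$.
\end{lem}
\begin{proof}
By Propositions~\ref{rate} and~\ref{upto}, there is $C_0\ge 1$ such that for every $L$,
\begin{equation}\label{block}
\PP(A(r,2^Lr))\le C_02^{-\xi L}\quad\text{for all }r\ge r_0(L).
\end{equation}
Choose $L$ with $\kappa C_02^\xi\le2^{aL}$. Discard the first piece and those below radius $r_0(L)$. Cut the others into groups of $L$ pieces, separated by single pieces. Then (i) follows by decoupling.

For (ii), choose $L$ with $S_L\ge2\cdot2^{-(\xi+a)L}$. The event $G[0,L)$ is open. By Corollary~\ref{ip} and the compactness of $\overline U$, the lattice event $G[k,k+L)$ has probability at least $S_L/2$ for all $k\ge k_0$, uniformly over starting directions in $U$ and $-U$. With positive probability, the two spines go straight to $\pm2^{k_0}e$, and each of their normal children is a leaf placed one step further along the axis. Intersect this event with the events $G[k_0+iL,k_0+(i+1)L)$, and use the Markov property.
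\end{proof}

\subsection{Loss of memory}
The next result says that the cost of avoiding each other a little longer hardly depends on the small scales. Its proof is deferred to Section~\ref{sec.memory}.

\begin{prop}\label{memory}
For every $\varepsilon\in(0,1/2)$ there is $\alpha>0$ such that, uniformly in $R^{1-\varepsilon}\le r\le R^{1-\varepsilon/2}$, $s\in[1,2]$ and $E\in\mathcal F_r$,
$$\big|\PP(E\cap A_{sR})\,\PP(A(r,R))-\PP(E\cap A_R)\,\PP(A(r,sR))\big|\lesssim R^{-\xi-\alpha}(r/R)^\xi.$$
\end{prop}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{main}]
The exponent~\eqref{defxi} depends only on $d$, $\lambda$ and $\lambda'$. By Proposition~\ref{upto} and monotonicity, $z(t)\asymp t^{-\xi}$. Below, $\alpha>0$ may decrease from line to line.

Fix $\varepsilon$ so small that Proposition~\ref{rate} gives
$$\PP(A(r,sR))=z(st)(1+\mathcal O(R^{-\alpha}))$$
whenever $t=R/r\in[R^{\varepsilon/2},R^\varepsilon]$ and $s\in[1,2]$. By Proposition~\ref{memory} and Lemma~\ref{rough}, uniformly in these $s,t$ and in $E\in\mathcal F_{\sqrt R}$,
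\begin{equation}\label{ratio}
\PP(E\cap A_{sR})=\frac{z(st)}{z(t)}\,\PP(E\cap A_R)+\mathcal O(R^{-\xi-\alpha}).
\end{equation}

First let $E$ be the sure event. Since $\PP(A_R)=R^{-\xi+o(1)}$, the ratio $z(st)/z(t)$ equals $\PP(A_{sR})/\PP(A_R)+\mathcal O(R^{-\alpha})$ for all $t\in[R^{\varepsilon/2},R^\varepsilon]$. Given a large $t$, take $R=t^{3/(2\varepsilon)}$. We get that $z(st')/z(t')$ oscillates by $\mathcal O(t^{-\alpha})$ as $t'$ ranges over $[t,2t]$. So this ratio converges at a polynomial rate, uniformly in $s$. Its limit must be $s^{-\xi}$, because $z(t)\asymp t^{-\xi}$.

Put $f_E(R)=R^\xi\,\PP(E\cap A_R)$. Then~\eqref{ratio} becomes $f_E(sR)-f_E(R)=\mathcal O(R^{-\alpha})$. Summing along dyadic scales, $f_E$ has a limit $C(E)$, and
$$\sup_{E\in\mathcal F_{\sqrt R}}|f_E(R)-C(E)|=\mathcal O(R^{-\alpha}).$$
Let $C$ be the limit for the sure event. If $C$ were zero, we would have $\PP(A_R)\lesssim R^{-\xi-\alpha}$, contradicting Lemma~\ref{rough}. This proves the first claim.

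On each $\mathcal F_r$, the function $\mathbb Q(E)=C(E)/C$ is a uniform limit of probability measures, hence a probability measure. These measures are consistent, and $\mathbb Q(A_r)=1$ for all $r$. Kolmogorov's extension theorem gives the second claim.
\end{proof}

\subsection{Proof of Proposition~\ref{memory}}\label{sec.memory}
We realize each product as a probability for two independent copies of the pair of trees. We show that the two copies regenerate together, after which their outer parts can be exchanged.

Take the base equal to $r$, and put $m=\lfloor\log_2r\rfloor$ and $n=\lfloor\log_2(R/r)\rfloor$. Then $m\lesssim n\asymp\log R$, with constants depending on $\varepsilon$. Let $(R_1,R_2)$ be $(sR,R)$ or $(R,sR)$. Let $\mathcal A$ be the event that the first copy satisfies $A_{R_1}$ and the second satisfies $A(r,R_2)$.

We consider the pieces $-m,\dots,n$ of the first copy and the pieces $0,\dots,n$ of the second. Piece $-m$ is extended back to time $0$, and piece $n$ ends at radius $R_1$ or $R_2$. The bound~\eqref{reach} still holds for them. A \emph{common regeneration} is an index $j\in[0,n)$ which is a regeneration for all these pieces, in both copies. Put
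$$\Lambda=2^{-\xi(m+2n)}\asymp R^{-\xi}(r/R)^\xi,$$
and call an event \emph{negligible} if its probability is $\mathcal O(2^{-cn}\Lambda)$ for some $c>0$.

We fix the constants in the following order. With $C_0$ as in~\eqref{block}, choose $\varepsilon_0$ such that $2\kappa^2C_0^24^\xi\sqrt{2\varepsilon_0}\le1/2$. Let $\gamma$ be given by Lemma~\ref{regen}, and put $b=\gamma/160$. A large $w$ is chosen in Step 1. Finally, $L$ is given by Lemma~\ref{regen} applied with $w+3$, so that $w\le L\le4w/\gamma$.

\emph{Step 1: long pieces are rare.} In a given copy, let $\Delta_k$ be the maximum of $|\log_2((\|x\|\vee1)/(2^kr))|$ over the points $x$ of piece $k$ of the two trees. Let $\Sigma$ be the sum of $\Delta_k\mathbf 1\{\Delta_k\ge w\}$ over all $k$ and both copies. Then
$$2^{\Sigma/2}\le\prod\big(1+2^{\Delta_k/2}\mathbf 1\{\Delta_k\ge w\}\big).$$
Expand this product. In each term, keep the non-intersection constraint only within the intervals between the selected indices, and use the Markov property. By~\eqref{reach}, a selected index contributes $\mathcal O(2^{-w/2})$. An interval contributes the bound of Lemma~\ref{rough}(i). So for every $a>0$,
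$$\EE[\mathbf 1_{\mathcal A}2^{\Sigma/2}]\le C_a'\,\Lambda\,2^{a(m+2n)}\big(1+C_a'2^{-w/2}\big)^{m+2n+2}.$$
Choose $a$ small and then $w$ large, so that the right-hand side is $\mathcal O(2^{bn/4}\Lambda)$. By Markov's inequality, $\mathcal A\cap\{\Sigma\ge bn\}$ is negligible.

\emph{Step 2: many blocks regenerate locally.} Place in $[0,n)$ a number $M=\lfloor n/(L+1)\rfloor$ of blocks of $L$ indices, separated by single indices. Call a block \emph{empty} if its pieces satisfy the lattice version of $\mathcal N_{L,w+3}$.

The absence of a regeneration is a closed condition. Also, by Lemma~\ref{nearmiss}, non-intersection may be replaced, up to an arbitrarily small error, by the closed condition that the rescaled distance is at least some $\eta>0$. Hence, by Corollary~\ref{ip} and Lemma~\ref{regen}, each block is empty with probability at most $2\varepsilon_04^{-\xi L}$ when $R$ is large.

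Apply decoupling in both copies. Use~\eqref{block} for the other blocks, and Lemma~\ref{rough}(i) for the pieces of index less than $-1$. For every $a>0$, the probability that $\mathcal A$ holds and at least $M/2$ blocks are empty is at most
$$C_a2^{-(\xi-a)m}\cdot2^M(\kappa^2C_0^2)^M(2\varepsilon_0)^{M/2}4^{-\xi LM}\lesssim C_a2^{am}2^{-M}\Lambda.$$
Taking $a$ small, this event is negligible.

\emph{Step 3: many common regenerations.} Suppose that $\mathcal A$ holds, that $\Sigma<bn$, and that fewer than $M/2$ blocks are empty. Each non-empty block contains an index $j$, at distance at least $w+3$ from its ends, which is a regeneration in both copies for the pieces of the block.

This index is a common regeneration, unless some piece $k$ outside the block, in one of the copies, has $\Delta_k\ge|k-j|-2\ge w$. Such a piece affects at most $(2\Delta_k+4)/L+2\le5\Delta_k/w$ blocks. So the number of affected blocks is at most $5bn/w$. This is at most $M/4$, because $M\ge n/(2L)\ge\gamma n/(8w)$. Thus there are at least $M/4$ common regenerations.

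\emph{Step 4: marking.} At a regeneration $j$, piece $j$ of the first tree lies in $r(O_j\cap I_{j+1})$, and goes from a point $x$ to a point $y$ with directions in $U$. Let $h_j(x,y)$ be the probability that the piece started at $x$ stays in this set and ends at $y$.

As a function of $x$, it is harmonic for a killed walk. At distance of order $2^jr$ from the boundary, the killing probability per step is $\mathcal O((2^jr)^{-2})$, by~\eqref{onearm}. Harnack's inequality holds for such functions. Indeed, given its exit point from a ball of radius of order $2^jr$, the walk spends an expected time $\mathcal O((2^jr)^2)$ in the ball, so by Jensen's inequality it survives with probability bounded below. Hence
$$\nu_j(y):=\min_xh_j(x,y)\asymp h_j(x,y),$$
where $x$ ranges over the possible starting points with direction in $U$.

Using extra randomness, mark each such piece with probability $\nu_j(y)/h_j(x,y)$. The probability that the piece is marked and ends at $y$ is then $\nu_j(y)$, whatever $x$ is. Mark the pieces of the second tree in the same way, with the opposite cone and a function $\nu_j'$. Call a common regeneration \emph{marked} if its four pieces are marked.

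Given the trees, common regenerations are marked independently, with probabilities bounded below. By Lemma~\ref{rough}(i), $\PP(\mathcal A)\le2^{o(n)}\Lambda$. Together with Steps 1--3, this shows that the part of $\mathcal A$ without a marked common regeneration is negligible.

\emph{Step 5: exchange.} Suppose that $j$ is a common regeneration. Then the constraint $\mathcal A$ splits into a constraint on the pieces below $j$ and a constraint on the pieces above $j$. Whether an index $i<j$ is a marked common regeneration depends only on the pieces below $j$ and their marks, since $O_j\subset O_{i+1}$. The event $E$, for the first copy, also depends only on these pieces. By the Markov property,
$$\PP(E,\ \mathcal A,\ \text{the first marked common regeneration is }j)=\pi_j\,F_j(R_1)\,F_j(R_2).$$
Here $\pi_j$ does not depend on $(R_1,R_2)$, and
\begin{align*}
F_j(R')=\sum_{y,y'}\nu_j(y)\nu'_j(y')\,\PP_{y,y'}\big(&T(0,\tau_{R'}]\subset rO_{j+1},\ T'(0,\tau'_{R'}]\subset-rO_{j+1},\\
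&T(0,\tau_{R'}]\cap T'(0,\tau'_{R'}]=\emptyset\big).
\end{align*}
The product is symmetric in $R_1$ and $R_2$. Summing over $j$, the two terms in the proposition differ by $\mathcal O(2^{-cn}\Lambda)$. \qed

\section{Proofs of Theorems~\ref{exact} and~\ref{bcap}}\label{sec.last}

\begin{proof}[Proof of Theorem~\ref{exact}]
Let $T$ be one-sided and $T'$ two-sided, with the same $\mu$, and put $\xi=\xi_d(1,2)$. Let $\Theta_k$ consist of $T'(0,k]$, of the vertex at the origin, and of an independent $\mu$-Galton--Watson progeny of this vertex. We root $\Theta_k$ at the $k$-th spine vertex. By the many-to-one formula and time reversal, $\Theta_k$ is the tree $\theta$ seen from a vertex of generation $k$.

Let $\ell_k\ge1$ be the number of vertices of $\Theta_k$ at the origin. In the definition of $\bca(\theta)$, share the contribution of each site equally among the vertices located there. For any nonnegative function $\Phi$ of the height and of the spatial diameter, we get
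\begin{equation}\label{identity}
\EE[\bca(\theta)\Phi(\theta)]=\sum_{k\ge0}\EE\Big[\Phi(\Theta_k)\,\frac{\mathbf 1\{T(0,\infty)\cap\Theta_k=\emptyset\}}{\ell_k}\Big].
\end{equation}

For the upper bound on $\xi$, take $\Phi=\mathbf 1\{s^2/2\le{\rm height}\le s^2\}$. By Lemma~\ref{fat}, the left-hand side is $\gtrsim s^{d-6}$. On the right, only $k\le s^2$ contributes. By~\eqref{onearm}, the height of $\Theta_k$ is at least $s^2/2$ with probability $\mathcal O((k+1)/s^2)$. Given $T$ and all the displacements, this event is increasing in the offspring numbers, while non-intersection is decreasing. So Harris' inequality applies.

Furthermore, for $a>0$, the probability that $\tau'_{k^{1/2-a}}>k$ decays faster than any power of $k$. By Lemma~\ref{rough}, the non-intersection probability is therefore at most $(k+1)^{-\xi/2+o(1)}$. Thus
$$s^{d-6}\lesssim s^{-2}\sum_{k\le s^2}(k+1)^{1-\xi/2+o(1)}\lesssim s^{-2}\big(1+s^{4-\xi+o(1)}\big).$$
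Since $d>4$, this forces $\xi\le8-d$.

For the lower bound, take $R=2^n$ with $n$ as in Lemma~\ref{rough}(ii), and $\Phi=\mathbf 1\{R\le{\rm diam}\le8R\}$. The left-hand side of~\eqref{identity} is $\mathcal O(R^{d-4}R^{-2})$. Intersect the event of Lemma~\ref{rough}(ii) with the following three events:
\begin{itemize}
\item the origin has no progeny;
\item $G[n,n+1)$ holds and $\tau'_{2R}-\tau'_R\ge cR^2$;
\item $T(\tau_{2R},\infty)\subset O_{n+1}$.
\end{itemize}
Each has conditional probability bounded below if $c$ is small. For the last one, steer $T$ along $\mathcal C$ up to a large multiple of $R$, and then use~\eqref{hitball}. On the intersection, the variable in the $k$-th term of~\eqref{identity} equals one for all $\tau'_R\le k\le\tau'_{2R}$. Hence $R^{d-6}\gtrsim R^{2-\xi-a}$ for every $a>0$, and $\xi\ge8-d$.

Finally, $\xi_d$ is symmetric, and nondecreasing in each parameter. By~\eqref{avoid}, multiplying $\lambda$ by $t\ge1$ raises the conditional non-intersection probability, given $W$ and $\bT'$, to the power $t$. By Jensen's inequality, $\xi_d(t\lambda,\lambda')\le t\,\xi_d(\lambda,\lambda')$. The remaining claims follow.
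\end{proof}

\begin{proof}[Proof of Theorem~\ref{bcap}]
Write $R=R_n$, and assume by Skorokhod's theorem that~\eqref{ise} holds almost surely. Fix $x\ne0$, and let $x_n$ be a lattice point closest to $Rx$. We claim that on the event $\{\mathcal K\subset B(0,\|x\|/4)\}$,
\begin{equation}\label{claim}
R^2\,v_{\theta_n}(x_n)\longrightarrow c_0\,u_{\mathcal K}(x)\quad\text{in probability}.
\end{equation}
Lemma~\ref{pde}, with $\rho=R^{9/10}$, bounds the upper limit by $c_0u_{\mathcal K^\eta}(x)$ for every $\eta>0$. This decreases to $c_0u_{\mathcal K}(x)$ as $\eta\to0$.

For the lower limit, fix a small $\eta$. Put $s=2\eta R$ and $h=\eta^{1/4}R$, and choose $J$ with $4s_J\le h<8s_J$. Take an $\eta R$-net of $B(0,\|x\|R/3)$ in $\ZZ^d$, with $\mathcal O(\eta^{-d})$ points. Here and below, constants may depend on $x$. Let $Y$ be the set of points $y$ of the net such that $\|y\|>h$ and $\theta_n$ meets $B(y,s)$. Put $H=\bigcup_{y\in Y}B(y,s)$.

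Since $\PP(|\theta|=n)\asymp R^{-6}$, the second bound of Lemma~\ref{lines} shows that $\theta_n$ is thick at all points of $Y$, except with probability $\mathcal O(\eta^{75-6-d})$. When it is, Lemma~\ref{beurling} and the first bound of Lemma~\ref{lines} give
$$v_{\theta_n}(x_n)\ge(1-Ce^{-cJ})\,v_H(x_n)-\mathcal O(\eta^{75-2-d}R^{-2}).$$
For large $n$, the set $H$ contains the $K\rho$-neighborhood of $R\cdot(\mathcal K\cap\{\|\cdot\|\ge3\eta^{1/4}\})$. By Lemma~\ref{pde},
$$\liminf_{n\to\infty}R^2v_H(x_n)\ge c_0\big(u_{\mathcal K}(x)-u_{B(0,3\eta^{1/4})}(x)\big).$$
Letting $\eta\to0$ proves~\eqref{claim}.

By~\cite[Theorem 1.1]{BDH1}, uniformly over nonempty $A\subset B(0,r)\cap\ZZ^d$ and $\|y\|\ge2r\ge 2$,
$$v_A(y)=g(y)\,\bca(A)\Big(1+\mathcal O\big((r/\|y\|)^{\frac{d-4}{2(d-1)}}\big)\Big).$$
Apply this with $A=\theta_n$ and $y=x_n$. Let $n\to\infty$ using~\eqref{claim}, and then let $\|x\|\to\infty$. We obtain
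$$R_n^{4-d}\,\bca(\theta_n)\longrightarrow\frac{c_0}{a_d}\,\bsc(\mathcal K)$$
in probability, which is the stated convergence. The limit is positive because $\mathcal K$ is capacity-equivalent to $[0,1]^4$ by~\cite{Del99}, and $d-4<4$.
\end{proof}

\end{document}
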